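\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{td}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\lambda}
\newcommand{\ol}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[The prime power conjecture in low degree]{The prime power conjecture for projective planes of low degree}
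\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that if the points, lines, and incidences of a projective plane of order $n$ are described by at most $n^c$ polynomials of degree at most $n^c$ over $\F_q$, then $n$ is a power of $q$. Here $c>0$ depends only on the number of variables.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

A \textit{projective plane} consists of a set $P$ of points, a set $L$ of lines, and a set $I\subset P\times L$ of incident pairs, or \textit{flags}, such that any two points lie on exactly one line, any two lines meet in exactly one point, and there are four points with no three on a line. A finite plane has $n^2+n+1$ points, with $n+1$ on each line, for an integer $n\geq 2$ called its \textit{order}. For example, suppose that $D$ is a \textit{perfect difference set} in a finite group $G$, so that each nonidentity element of $G$ equals $ab^{-1}$ for exactly one pair $a,b\in D$. If $|D|\geq 3$, then the translates of $D$ are the lines of a plane of order $|D|-1$.

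Finite fields give planes of every prime power order, and Singer~\cite{Singer} showed that these come from perfect difference sets in cyclic groups. Many other planes have been constructed since, but none has had a new order.

\begin{conjecture}[The prime power conjecture]\label{conj}
The order of every finite projective plane is a prime power.
\end{conjecture}

The only orders that have been ruled out are those $n\equiv 1,2\pmod 4$ that are not sums of two squares, by Bruck and Ryser~\cite{BR}, and $n=10$, by Lam, Thiel, and Swiercz~\cite{LTS}. More is known for planes with a large group of symmetries. The order is a prime power if the plane has a doubly transitive group, by Ostrom and Wagner~\cite{OW}, or an abelian group of order $n^2$, by Blokhuis, Jungnickel, and Schmidt~\cite{BJS}. Low and Schmidt~\cite{LS} recently showed that planes with an abelian group of order $n(n-1)$ are Desarguesian. For cyclic perfect difference sets, the conjecture has been checked up to $2\cdot 10^{10}$ by Gordon~\cite{Gordon}, and Peluse~\cite{Peluse} proved that there are $o(N/\log N)$ exceptional orders up to $N$. As Thas~\cite{Thas} points out, no structural reason is known for expecting prime powers in the absence of symmetry.

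In this paper, we prove the conjecture for all planes that can be written down using polynomials of low degree over a finite field. Say that a subset of $\F_q^r$ has \textit{complexity at most $d$} if it can be obtained by taking unions, intersections, and complements of the zero sets of at most $d$ polynomials of degree at most $d$.

\begin{theorem}\label{main}
For every $r\in\N$ there exists a $C>0$ such that the following holds. Let $d\geq 2$, and let $P,L\subset\F_q^r$ and $I\subset P\times L\subset\F_q^{2r}$ have complexity at most $d$. If $(P,L,I)$ is a projective plane of order $n>d^C$, then $n$ is a power of $q$.
\end{theorem}

There is no assumption on the symmetries of the plane, on the characteristic, or on the smoothness or irreducibility of the sets involved. Every plane of order $n$ has a description of complexity $O(n^2)$ over every large field, obtained by listing its flags. Theorem~\ref{main} says that a counterexample to Conjecture~\ref{conj} has no description of complexity below a fixed power of $n$, over any finite field.

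The theorem rules out a natural source of counterexamples. Sets of bounded complexity come in many sizes, such as $q+1$, $q^2-q+1$, or the number of points on an elliptic curve, and one could hope to use such a set as a line. This succeeds for generalized quadrangles, the closest relatives of projective planes: the quadrangles of order $(q-1,q+1)$ obtained from the symplectic quadrangle have bounded complexity (see~\cite[Chapter~3]{PT}). The planes of bounded complexity are also quite varied. They include the planes over all semifields of bounded dimension over $\F_q$, the Hall planes, and the Figueroa planes (see~\cite{Grundhofer}), the last of which are neither translation planes nor their duals.

Taking $P=L=G$ and $I=\{(g,h):gh^{-1}\in D\}$ and clearing denominators gives the following consequence for perfect difference sets, in groups that need not be abelian.

\begin{corollary}\label{cor}
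For every $r\in\N$ there exists a $C>0$ such that the following holds. Let $D$ be a perfect difference set in a subgroup $G$ of $\GL_r(\F_q)$, and assume that $G$ and $D$ have complexity at most $d$, where $d\geq 2$. If $|D|>d^C$, then $|D|-1$ is a power of $q$.
\end{corollary}

Singer's sets are of this form, with $r=3$ and $d=O(1)$. We stress that Conjecture~\ref{conj} itself remains open, even for cyclic difference sets. The condition that an element of $\F_q$ be a square has large complexity when $q$ is odd, so Theorem~\ref{main} also says nothing about constructions that use such conditions, as the nearfield and Hughes planes do.

The closest earlier results concern infinite planes. L\"owen~\cite{Lowen} showed that the lines of a compact connected topological plane of finite dimension are homotopy equivalent to spheres, and Kramer and Tent~\cite{KT} classified the algebraic generalized polygons over algebraically closed fields of characteristic zero. Theorem~\ref{main} can be viewed as an arithmetic analogue of L\"owen's theorem, since $q^k+1$ is the number of points on a variety with the cohomology of a $2k$-dimensional sphere. Joins and intersections in a topological plane are continuous by definition, however, while we begin with no continuity at all. Most of our proof consists of extending the plane to a valued field and showing that it has enough continuity there automatically.

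In Section~\ref{sec2}, we collect some facts about fields and constructible sets, and in Section~\ref{sec3} we outline the argument. We extend the plane to larger fields in Section~\ref{sec4}, prove the continuity statement in Section~\ref{sec5}, and compute the order in Section~\ref{sec6}. Section~\ref{sec5} relies on a continuation lemma for curves, which we prove in Section~\ref{sec7}.

\section{Notation and preliminaries}\label{sec2}

All fields in which we take points contain $\F_q$. For a tuple $u$ and a field $F$, we write $\td(u/F)$ for the transcendence degree of $F(u)$ over $F$. We abbreviate $\td(u/\F_q(v))$ to $\td(u/v)$ and $\td(u/\F_q)$ to $\td(u)$. The tuple $u$ \textit{specializes} to $u'$ over $F$ if every polynomial over $F$ vanishing at $u$ vanishes at $u'$. When $F$ is not mentioned, it is $\F_q$. We will often use the following standard fact.

\begin{lemma}\label{spec}
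If $u$ specializes to $u'$ over $F$ and $\td(u'/F)\geq\td(u/F)$, then $u$ and $u'$ satisfy the same polynomial equations over $F$. In particular, they lie in the same constructible sets defined over $F$.
\end{lemma}

A \textit{valued field} will always be complete with respect to a nontrivial nonarchimedean absolute value. If it has valuation ring $\OO$ and residue field $\kappa$, we say that a tuple $u$ \textit{reduces to} $u_0\in\kappa^s$ if $u\in\OO^s$ and its image in $\kappa^s$ is $u_0$. In this case, $u$ specializes to $u_0$.

\begin{definition}
A field $K$ is \emph{regular} if $\F_q$ is algebraically closed in $K$, and \emph{admissible} if $K\otimes_{\F_q}\ol{\F}_q$ is an algebraically closed field. A \emph{Frobenius lift} over a regular field $K$ is an element of $\Aut(\ol K/K)$ that acts on $\ol{\F}_q$ as $a\mapsto a^q$.
\end{definition}

Equivalently, $K$ is admissible if it is perfect and $\Gal(\ol K/K)\to\Gal(\ol\F_q/\F_q)$ is an isomorphism. Thus $\F_q$ is admissible, and so is every relatively algebraically closed subfield of an admissible field. No proper algebraic extension of an admissible field is regular. The fixed field of a Frobenius lift is admissible, since its Galois group is procyclic and surjects onto $\widehat{\Z}$. So every regular field has an admissible algebraic extension.

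\begin{lemma}\label{fields}
\begin{enumerate}
\item A valued field is regular if and only if its residue field is.
\item An admissible valued field has admissible residue field and divisible value group.
\item Every regular valued field embeds isometrically in an admissible valued field. If $F$ is admissible, then $F((t))$ embeds in an admissible valued field with residue field $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first statement is Hensel's lemma, and the second holds because $\ol K=K\ol\F_q$ is unramified over $K$. For the third, take an admissible algebraic extension and complete it. The completion is perfect and, by Krasner's lemma, has the same Galois group. Its residue field is regular and algebraic over the original one, and so equals $F$ in the case of $F((t))$.
\end{proof}

The next lemma is the basic counting argument in the theory of exceptional covers (see~\cite{FGS} and~\cite{GTZ}).

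\begin{lemma}\label{average}
Let $H$ be a regular field and let $Z\subset\ol H^s$ be a finite set that is stable under $\Aut(\ol H/H)$. The average number of points of $Z$ fixed by a Frobenius lift equals the number of orbits consisting of points $z$ for which $H(z)$ is regular.
\end{lemma}
\begin{proof}
The Frobenius lifts form a coset of the normal subgroup $G_0=\Aut(\ol H/H\ol\F_q)$. The probability that one of them fixes $z$ is $1/|G_0z|$ if the coset preserves the set $G_0z$, and is zero otherwise. Since the coset generates $\Aut(\ol H/H)$ topologically, the first case occurs exactly when $G_0z$ is the whole orbit of $z$. This says that $H(z)$ is regular.
\end{proof}

We define complexity for constructible subsets of affine space over $\F_q$ just as for sets of rational points. Below, implied constants depend only on the number of variables. By B\'ezout's inequality (see~\cite{Heintz}), a constructible set of complexity at most $d$ is a disjoint union of $d^{O(1)}$ irreducible locally closed sets of complexity $d^{O(1)}$. Likewise, Zariski closures, geometric components, singular loci, and images under projections have complexity $d^{O(1)}$.

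We also need the Lang--Weil bound with polynomial dependence on the degree~\cite{CM}, in the following form. A set of dimension $j$ and complexity at most $d$ has at most $d^{O(1)}q^j$ points over $\F_q$. It has at least $q^j/2$ such points if it is locally closed and geometrically irreducible and $q$ exceeds a suitable power of $d$.

\begin{lemma}\label{strata}
Let $X$ be a constructible set defined over an admissible field $F$. There are disjoint, geometrically irreducible, locally closed sets $X_1,\dots,X_s\subset X$ defined over $F$ such that $X(K)=\bigcup_iX_i(K)$ for every admissible $K\supset F$. If $F=\F_q$ and $X$ has complexity at most $d$, then $s$ and the complexities of the $X_i$ are $d^{O(1)}$.
\end{lemma}
\begin{proof}
We may assume that $X$ is locally closed and irreducible over $F$. If it is not geometrically irreducible, then $\Gal(\ol K/K)$ permutes its geometric components transitively, so $X(K)$ lies in their intersection. This intersection is defined over $F$ and has smaller dimension, and we conclude by induction.
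\end{proof}

We call the $X_i$ the \textit{strata} of $X$. Their function fields are regular, so the largest dimension of a stratum is the largest value of $\td(x/F)$ for $x\in X(K)$ and $K\supset F$ admissible. We call this number the \textit{rank} of $X$. It does not change when $F$ is replaced by a larger admissible field.

\section{Outline of the proof of Theorem~\ref{main}}\label{sec3}

The polynomials describing our plane define an incidence structure $\Pi(K)$ over any field $K$. This is usually not a plane when $K$ is algebraically closed, since, for example, a semifield of dimension greater than one acquires zero divisors there. We first show that it is a plane whenever $K$ is admissible. This is the only step that uses the hypothesis $n>d^C$. All lines then have the same rank $k$, and our goal is to prove that $n=q^k$.

Let $K$ be an admissible valued field, and call two points or two lines close if they have the same reduction. The main step is to show that, near a generic flag, the plane has the following property: if a point $x$ is close to lying on a line $m$, then every line through $x$ is either close to $m$ or meets $m$ close to $x$. For the usual plane over $K$, this just says that the maximal ideal of $\OO$ is prime.

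There are two difficulties in proving this. The first is that the intersection of two lines need not be a rational function of their coordinates, since it may be the only rational solution of a system with many solutions over $\ol K$. We show that this distinguished solution nevertheless varies continuously along arcs in Berkovich curves. The second is that a line is only a constructible set, and so could have isolated points, or be missing some of its limit points. Such points are too few to affect the size of $n$ to leading order, but they must be controlled to get an exact formula. We use the axioms of a plane to show that each of these defects forces the other, in a position where it cannot occur.

To see why the continuity property should determine $n$, imagine an Euler characteristic that gives a $k$-dimensional residue ball the value $b$. Projecting from $x$ shows that a line is the union of two balls that overlap in an annulus, and so it has Euler characteristic $2b-(b-1)=b+1$. We make this precise by taking traces of Frobenius on Verdier duals, much as duality of constructible functions is used in real algebraic geometry~\cite{MP}. This gives $b=q^{-k}$. Since duality inverts the eigenvalues of Frobenius, it follows that a line has $q^k+1$ points.

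\section{Enlarging the field}\label{sec4}

For the rest of the paper, we fix a plane as in Theorem~\ref{main}, with $C$ sufficiently large in terms of $r$. We regard $P$, $L$, and $I\subset P\times L$ as constructible sets, and write $\Pi(K)=(P(K),L(K),I(K))$. Note that $q>d^{2C/r}$, since $n^2\leq q^r$. In this section, we prove the following.

\begin{proposition}\label{extend}
For every admissible field $K$, the structure $\Pi(K)$ is a projective plane. Further, there is an integer $k\geq 1$ such that $P$ and $L$ have rank $2k$, the set $I$ has rank $3k$, and every flag $(x,\ell)$ of $\Pi(K)$ satisfies $\td(x/\ell)\leq k$ and $\td(\ell/x)\leq k$.
\end{proposition}

The proof rests on a version for constructible sets of the principle that a bijection of low degree is exceptional~\cite{GTZ}.

\begin{lemma}\label{transfer}
Let $X\subset\A^a\times\A^b$ and $Y\subset\A^a$ have complexity at most $d$, and let $f$ be the projection to $\A^a$. Assume that $q$ exceeds a sufficiently large power of $d$. If $f$ gives a bijection from $X(\F_q)$ to $Y(\F_q)$, then it gives a bijection from $X(K)$ to $Y(K)$ for every admissible $K$.
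\end{lemma}
\begin{proof}
By Lemma~\ref{strata} and the Lang--Weil bound, a set of complexity $d^{O(1)}$ with no points over $\F_q$ has no points over any admissible field. Applying this to $X\setminus f^{-1}(Y)$ and to the set of pairs of distinct points of $X$ with the same image shows that $f$ maps $X(K)$ injectively into $Y(K)$. It now suffices to find a set $Y'$ of complexity $d^{O(1)}$ with $f(X(K))=Y'(K)$ for all admissible $K$, since we can then apply the same observation to $Y\setminus Y'$.

We construct $Y'$ by induction on $\dim X$, using only the injectivity of $f$. By Lemma~\ref{strata}, we may assume that $X$ is locally closed and geometrically irreducible. Let $V$ be the closure of $f(X)$. Counting points over $\F_q$ shows that $\dim V=\dim X$. The fiber over the generic point of $V$ is thus a single finite orbit, whose field $\F_q(X)$ is regular. Each Frobenius lift over $\F_q(V)$ fixes at most one point of this fiber, by injectivity over its fixed field, and so fixes exactly one by Lemma~\ref{average}. It follows that if $K$ is admissible, then $f(X(K))$ contains every $y\in V(K)$ with $\td(y)=\dim V$.

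Let $\ol X$ be the closure of $X$ in $\A^a\times\PP^b$, and let $W$ be the union of $f(\ol X\setminus X)$ and the singular locus of $V$. This is a proper closed subset of $V$ of complexity $d^{O(1)}$. Any $y\in(V\setminus W)(K)$ is a smooth point, and so is the constant term of some $\tilde y\in V(K[[t]])$ with $\td(\tilde y)=\dim V$. By Lemma~\ref{fields} and the previous paragraph, $\tilde y$ has a preimage in $X$ over an admissible valued field with residue field $K$. The reduction of this preimage is a point of $\ol X(K)$ above $y$, which lies in $X$ because $y\notin W$. So $f(X(K))$ contains $(V\setminus W)(K)$, and we finish by applying the induction hypothesis to $X\cap f^{-1}(W)$. There are $O(1)$ steps in the induction, so all complexities remain $d^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{extend}]
Apply Lemma~\ref{transfer} to the projection from the set of triples $(x,x',\ell)$ with $x\neq x'$ both on $\ell$ to the set of pairs of distinct points, and to the dual projection. Since $\Pi(K)$ contains $\Pi(\F_q)$, this shows that it is a plane.

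We write $xx'$ for the line through two points and $\ell\cap\ell'$ for the point on two lines. The line $xx'$ is algebraic over $\F_q(x,x')$, since the relative algebraic closure of this field in $K$ is admissible, and similarly for $\ell\cap\ell'$. So, if $F$ is admissible and $x$ is a point of $\Pi(F)$ not on a line $\ell$ of $\Pi(F)$, then the bijection $y\mapsto xy$ between points on $\ell$ and lines through $x$ preserves transcendence degree over $F$. It follows that all lines and pencils of $\Pi(F)$ have the same rank $k$ as a fixed line $\ell_0$ of $\Pi(\F_q)$. Taking $F$ to be the relative algebraic closure of $\F_q(\ell)$ or $\F_q(x)$ gives the two inequalities.

Fix two points of $\Pi(\F_q)$ on $\ell_0$. The points off $\ell_0$ correspond to pairs of lines other than $\ell_0$, one through each of these two points. Hence $P$ has rank $2k$, and dually so does $L$, and $I$ has rank $3k$. Finally, if $k=0$, then $|P(\F_q)|\leq d^{O(1)}$ by Lemma~\ref{strata}, contradicting $n>d^C$.
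\end{proof}

From now on, we replace $P$ and $L$ by the unions of their strata, and then $I$ by the union of the strata of $I\cap(P\times L)$. This does not change $\Pi(K)$ for admissible $K$, and ensures that the three sets have dimensions $2k$, $2k$, and $3k$.

\section{A continuity property}\label{sec5}

We call a point or line $y$ \textit{generic over $F$} if $\td(y/F)=2k$, and simply \textit{generic} when $F=\F_q$. A point $x$ on a line $\ell$ is a \textit{generic point of $\ell$} if $\td(x/\ell)=k$, and a flag $(x,\ell)$ is \textit{generic} if $\td(x,\ell)=3k$. Thus, a flag $(x,\ell)$ is generic if and only if $\ell$ is generic and $x$ is a generic point of $\ell$. Every definition and result in this section has a dual, obtained by exchanging points and lines.

Let $K$ be an admissible valued field with valuation ring $\OO$ and residue field $\kappa$, and let $(x_0,m_0)$ be a generic flag of $\Pi(\kappa)$. Set
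\[
B:=\{x\in P(K):x\text{ reduces to }x_0\}\quad\text{and}\quad B^*:=\{m\in L(K):m\text{ reduces to }m_0\}.
\]
In this section, we prove the continuity property described in Section~\ref{sec3}:

\begin{proposition}\label{cont}
If a line $\ell\notin B^*$ of $\Pi(K)$ contains a point of $B$, then $\ell\cap m\in B$ for every $m\in B^*$.
\end{proposition}

We will use two consequences of Proposition~\ref{extend}, the first by way of Lemma~\ref{spec} and the second by the additivity of transcendence degree.
\begin{enumerate}[(a)]
\item If a flag specializes to a pair $(x,m)$, which in turn specializes to a generic flag, then $(x,m)$ is a generic flag. Similarly, a point that specializes to a generic point satisfies the same equations over $\F_q$ as that point.
\item Let $F$ contain the coordinates of a line $\ell$. A line $m\neq\ell$ is generic over $F$ if and only if $x=\ell\cap m$ satisfies $\td(x/F)=\td(m/F(x))=k$.
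\end{enumerate}

\begin{lemma}\label{lift}
Let $F_0\subset F_1\subset\kappa$ be finitely generated fields. Any $\F_q$-embedding $\iota:F_0\to\OO$ lifting the inclusion of $F_0$ in $\kappa$ extends to such an embedding of $F_1$. In particular, if $x\in B$ and $F\subset K$ is a countable field containing its coordinates, then some $m\in B^*$ through $x$ has $\td(m/F)=k$.
\end{lemma}
\begin{proof}
Adjoin generators one at a time. Transcendental generators can be lifted arbitrarily, separable ones by Hensel's lemma, and purely inseparable ones because $K$ is perfect. For the second statement, $x_0\mapsto x$ defines an embedding of $\F_q(x_0)$ by~(a), which we extend to $\F_q(x_0,m_0)$. Since residue classes are uncountable, the lifts of the $k$ transcendental generators can be taken to be algebraically independent over $F$.
\end{proof}

We also need an algebraic notion of limit. We say that a tuple $v$ in an extension of $K$ \textit{tends to} $u\in K^s$ if there are a smooth irreducible curve $\mathcal C$ over $K$, a point $c\in\mathcal C(K)$, and a morphism $\mathcal C\to\A^s$ sending the generic point to $v$ and $c$ to $u$. Constant morphisms are allowed. In this situation, $\mathcal C$ is geometrically irreducible and $v$ specializes to $u$ over $K$. A tuple $x\in K^r$ is \textit{adherent} to a line $\ell$ of $\Pi(K)$ if some generic point of $\ell$ tends to $x$.

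If $x$ is adherent to $\ell$, then $\ell$ has generic points in $P(K)$ arbitrarily close to $x$. Indeed, every neighborhood of $c$ in $\mathcal C(K)$ is uncountable, while all but countably many points of $\mathcal C(K)$ have images satisfying the same equations over $\F_q(\ell)$ as $v$.

The following lemma lets us follow the intersection of a fixed line with a moving one. We defer its proof to Section~\ref{sec7}.

\begin{lemma}\label{continuation}
Let $w$, $\alpha$, and $\beta$ be lines of $\Pi(K)$. Assume that $\alpha$ and $\beta$ reduce to the same generic line $y_0$ of $\Pi(\kappa)$, that $\alpha$ is generic over $\F_q(w)$, and that $\alpha\cap w$ reduces to $z_0\in\kappa^r$. Then at least one of the following holds.
\begin{enumerate}[\upshape (i)]
\item There are a tuple $z\in K^r$ reducing to $z_0$ and a line $y$, generic over $\F_q(w)$, such that $(y,y\cap w)$ tends to $(\beta,z)$.
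\item Over some admissible valued extension of $K$, there is a line $y\neq w$ reducing to $y_0$ such that $y\cap w$ reduces to a tuple $z_1\neq z_0$ that specializes to $z_0$ over $\kappa$.
\end{enumerate}
\end{lemma}

We apply this twice. In each case, alternative~(ii) will contradict the axioms of a plane.

\begin{lemma}\label{join}
Let $x_1,x_2\in P(K)$ reduce to distinct points $\ol x_1,\ol x_2$, and assume that $(\ol x_1,m_0)$ and $(\ol x_2,m_0)$ are generic flags. Then $x_1x_2\in B^*$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lift} and its dual, there are a line $m\in B^*$ through $x_1$ with $\td(m/x_1)=k$ and a point $\alpha$ on $m$ that reduces to $\ol x_2$ and has $\td(\alpha/x_1,m)=k$. By the dual of~(b), $\alpha$ is generic over $\F_q(x_1)$. Apply the dual of Lemma~\ref{continuation} with $w=x_1$, $\beta=x_2$, and $z_0=m_0$.

In case~(ii), each pair $(\ol x_i,z_1)$ is the reduction of a flag and specializes to $(\ol x_i,m_0)$, and so is a flag by~(a). Then $z_1$ and $m_0$ are distinct lines through $\ol x_1$ and $\ol x_2$ over an admissible residue field, which is impossible. So~(i) holds. Each pair $(x_i,z)$ is then a specialization of a flag and reduces to $(\ol x_i,m_0)$, and so is a flag. Thus $x_1x_2=z\in B^*$.
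\end{proof}

\begin{lemma}\label{thick}
Let $\ell\notin B^*$ be a line with a generic point in $B$. Then every $m\in B^*$ contains a point of $B$ that is adherent to $\ell$. If $m$ is generic over $\F_q(\ell)$, then $\ell\cap m\in B$.
\end{lemma}
\begin{proof}
Let $x\in B$ be a generic point of $\ell$. By Lemma~\ref{lift} and~(b), some $\alpha\in B^*$ through $x$ is generic over $\F_q(\ell)$. Apply Lemma~\ref{continuation} with $w=\ell$, $\beta=m$, and $z_0=x_0$.

In case~(ii), $(z_1,m_0)$ is a generic flag by~(a). Lemma~\ref{join}, applied over the larger field to the points $x$ and $y\cap\ell$, then shows that $\ell$ reduces to $m_0$, contrary to our assumption. So~(i) holds. The pair $(z,m)$ is a flag by~(a), and $y\cap\ell$ is a generic point of $\ell$ by~(b), so $z$ is the required point. If $m$ is generic over $\F_q(\ell)$, then Lemma~\ref{spec} shows that $(m,z)$ and $(y,y\cap\ell)$ satisfy the same equations over $\F_q(\ell)$, so that $z=\ell\cap m$.
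\end{proof}

It remains to compare the points on a line with the points adherent to it.

\begin{lemma}\label{isolated}
If a line $\ell$ has a generic point in $B$, then every $x\in B$ that lies on $\ell$ is adherent to $\ell$.
\end{lemma}
\begin{proof}
If $\ell\in B^*$, then $x$ is itself a generic point of $\ell$. Otherwise, choose $m\in B^*$ through $x$ with $\td(m/\ell,x)=k$. By Lemma~\ref{thick}, some point $z$ of $m$ is adherent to $\ell$. Suppose that $z\neq x$. Then $m=xz$ is algebraic over $\F_q(x,z)$, so $\td(z/\ell)\geq k$. As $z$ is a specialization over $\F_q(\ell)$ of a generic point of $\ell$, Lemma~\ref{spec} shows that $z$ lies on $\ell$. The distinct lines $\ell$ and $m$ then have two points in common, which is impossible.
\end{proof}

\begin{lemma}\label{holes}
If $x\in B$ is adherent to a line $\ell\notin B^*$, then $x$ lies on $\ell$.
\end{lemma}
\begin{proof}
Suppose not. The line $\ell$ has generic points arbitrarily close to $x$, and hence in $B$. Intersecting $\ell$ with a line of $B^*$ that is generic over $\F_q(\ell,x)$ and using Lemma~\ref{thick}, we obtain a point $x'\in B$ on $\ell$ with $\td(x'/\ell,x)=k$. Set $m:=xx'$. Since $x'=\ell\cap m$, we have $\td(m/\ell,x)=k$, and so $(x,m)$ is a generic flag. In particular, $m$ has a generic point in $B$, and Lemma~\ref{isolated} shows that $x'$ is adherent to $m$. We will perturb $\ell$ and $m$ so that they meet both near $x$ and near $x'$.

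To do this, we regard $K$ as a residue field. Let $K_1$ be an admissible valued extension of $K((t))$, with the $t$-adic absolute value, whose residue field is $K$. Let $B_1$ and $B_1^*$ be the sets of points and lines of $\Pi(K_1)$ reducing to $x$ and $m$, respectively. Since $(x,m)$ is a generic flag, Lemma~\ref{thick} applies to these sets.

Expanding in a local parameter on the curve witnessing that $x'$ is adherent to $m$ gives a generic point $u\in K[[t]]^r$ of $m$ with constant term $x'$. By~(a), the assignment $x'\mapsto u$ defines an embedding $\iota$ of $\F_q(x')$ in the valuation ring of $K_1$. Use Lemma~\ref{lift} to extend $\iota$ to a finitely generated subfield of $K$ over which $\ell$, $x$, and the data witnessing that $x$ is adherent to $\ell$ are all defined. Set $\ell_1:=\iota(\ell)$. Then $u=\iota(x')$ is a generic point of $\ell_1$, and $\ell_1\notin B_1^*$ because it reduces to $\ell\neq m$. Also, $\iota(x)\in B_1$ is adherent to $\ell_1$, so $\ell_1$ has a generic point in $B_1$.

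The flag $(u,m)$ is generic, so $m$ is the generic point of a $k$-dimensional variety over the perfect closure of $\F_q(u)$, and is a smooth point of it. By the implicit function theorem over $K_1$, this variety has a point $m_1$ reducing to $m$ with $\td(m_1/\ell_1,u)=k$. By Lemma~\ref{spec}, $m_1$ is a line through $u$, and by~(b) it is generic over $\F_q(\ell_1)$. Lemma~\ref{thick} now gives $u=\ell_1\cap m_1\in B_1$. This is a contradiction, since $u$ reduces to $x'\neq x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cont}]
By Lemmas~\ref{thick} and~\ref{holes}, the proposition holds whenever $\ell$ has a generic point in $B$. We show that this is always the case. Let $x\in B$ lie on $\ell$, choose $m\in B^*$ generic over $\F_q(\ell)$, and set $x':=\ell\cap m$. By~(b), $x'$ is a generic point of $\ell$ and $m$ is a generic line through $x'$. If $x'\notin B$, then the dual of the case already proved shows that the line joining $x'$ to any point of $B$ lies in $B^*$. But $x'x=\ell\notin B^*$. So $x'\in B$, as required.
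\end{proof}

\section{Computing the order}\label{sec6}

In this section, we deduce Theorem~\ref{main} from Proposition~\ref{cont} by counting over the fields $\F_{q^e}$. We pass between these fields and admissible ones using ultraproducts, as in Ax's work~\cite{Ax}. If $e_j$ is coprime to $j!$ for each $j$, then any nonprincipal ultraproduct of the fields $\F_{q^{e_j}}$ is admissible, since it is perfect and its only extension of degree $s$ is obtained by adjoining $\F_{q^s}$. By Proposition~\ref{extend} and \L o\'s's theorem, there is therefore an $M\in\N$ such that $\Pi(\F_{q^e})$ is a projective plane for all $e$ coprime to $M$. We will replace $M$ by a multiple finitely many times below.

Fix a prime $\lambda\nmid q$, and let $\Fr$ denote the geometric Frobenius. A constructible subset $X$ of a projective $\F_q$-scheme $Z$ defines a class in the Grothendieck group of constructible $\Ql$-sheaves on $Z$, namely the sum of the constant sheaves on its locally closed pieces, extended by zero. For $z\in Z(\F_{q^e})$, let $\delta_X(z)$ be the trace of $\Fr^e$ on the stalk at $z$ of the Verdier dual of this class.

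The function $\delta_X$ is additive in $X$, and $\delta_X(z)$ depends only on the part of $X$ in a Zariski neighborhood of $z$. If $z\in X$, and near $z$ the set $X$ is closed and smooth of dimension $s$, then
\begin{equation}\label{smooth}
\delta_X(z)=q^{-es},
\end{equation}
because the dualizing complex is $\Ql(s)[2s]$. The next lemma says that identities between point counts can be dualized.

\begin{lemma}\label{dual}
Let $f_i:Z_i\to Z$ be finitely many morphisms of projective $\F_q$-schemes, let $X_i\subset Z_i$ be constructible, and let $E_i$ be virtual $\lambda$-adic representations of $\Gal(\ol\F_q/\F_q)$. Assume that
\[
\sum_i\tr(\Fr^e\mid E_i)\,\#\{x\in X_i(\F_{q^e}):f_i(x)=z\}=0
\]
for all $e$ coprime to $M$ and $z\in Z(\F_{q^e})$. Then, for the same $e$ and $z$,
\[
\sum_i\tr(\Fr^{-e}\mid E_i)\sum_{\substack{x\in Z_i(\F_{q^e})\\ f_i(x)=z}}\delta_{X_i}(x)=0.
\]
\end{lemma}
\begin{proof}
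By the Grothendieck--Lefschetz trace formula, the first expression is the trace function of a class $\mathcal F$ on $Z$. Since duality commutes with proper pushforward, the second is the trace function of the dual class $\mathbb D\mathcal F$. For each prime $s\mid M$, let $R_s$ be the regular representation of $\Gal(\F_{q^s}/\F_q)$, and set $R:=\bigotimes_{s\mid M}(s\cdot\mathbf 1-R_s)$. This virtual representation is self-dual, and $\tr(\Fr^e\mid R)\neq 0$ exactly when $e$ is coprime to $M$. So $\mathcal F\otimes R$ has trace zero over every finite extension of $\F_q$, and is therefore the zero class by~\cite[Th\'eor\`eme~1.1.2]{Laumon}. Hence $\mathbb D\mathcal F\otimes R=0$, and the lemma follows by taking traces.
\end{proof}

We also need to know that $\delta_X$ is supported on rational limit points of $X$. For this we use de Jong's theorem on Galois alterations~\cite[Section~5]{deJong}: if $V$ is an integral projective $\F_q$-scheme, then there are a smooth integral projective $\F_q$-scheme $V'$, a finite group $\Gamma$ of automorphisms of $V'$, and a $\Gamma$-invariant surjection $V'\to V$ such that $\F_q(V')^\Gamma$ is a finite purely inseparable extension of $\F_q(V)$.

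\begin{lemma}\label{support}
Let $X$ be a constructible subset of a projective $\F_q$-scheme $Z$. There are finitely many morphisms $f_i:Z_i\to Z$, with $Z_i$ smooth and projective and $f_i^{-1}(X)$ containing a dense open subset of $Z_i$, such that the following holds. For all $e$ coprime to a suitable $M$, the function $\delta_X$ on $Z(\F_{q^e})$ vanishes outside of $\bigcup_if_i(Z_i(\F_{q^e}))$.
\end{lemma}
\begin{proof}
By additivity and induction on the dimension, we may assume that $X$ is irreducible and locally closed, and may replace it by a dense open subset. Apply de Jong's theorem to its closure. After shrinking $X$, the group $\Gamma$ acts simply transitively on the geometric points of $V'$ above each geometric point of $X$. For $\gamma\in\Gamma$, let $f_\gamma:Z_\gamma\to Z$ be the twist of $V'\to Z$ by $\gamma$, so that $Z_\gamma(\F_{q^e})$ consists of the points of $V'(\ol\F_q)$ on which the $q^e$-th power map agrees with $\gamma^e$. If $e$ is coprime to $|\Gamma|$, then $\gamma\mapsto\gamma^e$ is a bijection, so each of the $|\Gamma|$ points above any $z\in X(\F_{q^e})$ lies in $Z_\gamma(\F_{q^e})$ for exactly one $\gamma$. Lemma~\ref{dual} now gives
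\[
|\Gamma|\,\delta_X(z)=\sum_{\gamma\in\Gamma}\sum_{\substack{x\in Z_\gamma(\F_{q^e})\\ f_\gamma(x)=z}}\delta_{f_\gamma^{-1}(X)}(x)
\]
for all $z\in Z(\F_{q^e})$, which proves the lemma.
\end{proof}

We will apply these lemmas to the following sets, each viewed inside of a power of $\PP^r$:
\begin{align*}
A&:=(P\times L)\setminus I,\\
S_1&:=\{(x,\ell,m):(x,\ell)\in I\text{ and }(x,m)\in A\},\\
S_2&:=\{(x,x',m):(x',m)\in I\text{ and }(x,m)\in A\},\\
S&:=\{(x,\ell,x',m):(x,\ell),(x',\ell),(x',m)\in I,\ x\neq x',\text{ and }\ell\neq m\}.
\end{align*}

\begin{lemma}\label{local}
There is a geometrically irreducible locally closed set $I^\circ\subset I$ of dimension $3k$ such that, for all $e\in\N$ and $(x,m)\in I^\circ(\F_{q^e})$, we have
\[
\delta_A(x,m)=b^4-b^3,\qquad\delta_{S_1}(x,m,m)=\delta_{S_2}(x,x,m)=b^5-b^4,
\]
and
\[
\delta_S(x,m,x,m)=b^5-2b^4+b^3,
\]
where $b:=q^{-ke}$.
\end{lemma}
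\begin{proof}
Take a stratum $I^\circ$ of $I$ of dimension $3k$. It dominates strata $P^\circ$ and $L^\circ$ of dimension $2k$. After shrinking all three, we may assume that they are smooth, that they are open in the closures of $I$, $P$, and $L$, respectively, and that $I^\circ\subset P^\circ\times L^\circ$. A reduced variety over a perfect field is generically smooth. So, shrinking further, we may assume that each of $I^\circ\to P^\circ$ and $I^\circ\to L^\circ$ becomes smooth of relative dimension $k$ after a finite radicial surjective base change and passage to the reduced scheme. These operations are universal homeomorphisms, and do not affect dualizing complexes. Thus~\eqref{smooth} holds for all iterated fiber products of $I^\circ$ over $P^\circ$ and $L^\circ$.

The sets $P\times L$, $I\times_PI$, and $I\times_LI$ have dimension $4k$ near the points in question, and $I\times L$, $P\times I$, and $I\times_LI\times_PI$ have dimension $5k$. The first three formulas follow, since $S_1=(I\times L)\setminus(I\times_PI)$ and $S_2=(P\times I)\setminus(I\times_LI)$. The set $S$ is obtained from $I\times_LI\times_PI$ by removing the loci $x=x'$ and $\ell=m$. These are copies of $I\times_PI$ and $I\times_LI$ that meet in a copy of $I$, and this gives the last formula.
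\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a line of $\Pi(\F_q)$. By the trace formula, there is a virtual representation $E$ such that this line has $\tr(\Fr^e\mid E)+1$ points over $\F_{q^e}$ for all $e\in\N$. Set $n_e:=\tr(\Fr^e\mid E)$ for all $e\in\Z$. Then $n_1=n$, and $n_e$ is the order of $\Pi(\F_{q^e})$ whenever $e\in\N$ is coprime to $M$.

Suppose that $n\neq q^k$. The function $e\mapsto n_{-e}-q^{-ke}$ is a finite linear combination of exponentials with nonzero bases, and does not vanish at $e=-1$. By the nonvanishing of Vandermonde determinants, it cannot vanish at all large terms of an arithmetic progression containing $-1$. So, for each $j\in\N$, we can choose $e_j>j$ such that
\begin{equation}\label{bad}
e_j\equiv -1\pmod{j!}\qquad\text{and}\qquad n_{-e_j}\neq q^{-ke_j}.
\end{equation}
Let $\kappa$ be a nonprincipal ultraproduct of the fields $\F_{q^{e_j}}$. It is admissible and, by the Lang--Weil bound and countable saturation, $I^\circ(\kappa)$ contains a generic flag $(x_0,m_0)$.

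Let $f_i:Z_i\to(\PP^r)^4$ be the morphisms obtained by applying Lemma~\ref{support} to $S$. Suppose that some $z\in Z_i(\kappa)$ has image $(x_0,\ell,x',m_0)$. Since $Z_i$ is smooth, $z$ lifts to a $\kappa[[t]]$-point whose image lies in $S(\kappa((t)))$. Embed $\kappa((t))$ in an admissible valued field $K$ with residue field $\kappa$. We get an element of $S(K)$ whose first entry lies in $B$ and whose last entry lies in $B^*$. By Proposition~\ref{cont}, either its second entry lies in $B^*$ or its third lies in $B$. That is, $\ell=m_0$ or $x'=x_0$.

This is a first-order property of $(x_0,m_0)$. By \L o\'s's theorem and Lemma~\ref{support}, there are thus an $e=e_j$ coprime to $M$ and a flag $(x,m)\in I^\circ(\F_{q^e})$ such that the function
\[
g(\ell,x'):=\delta_S(x,\ell,x',m),\qquad \ell,x'\in\PP^r(\F_{q^e}),
\]
vanishes unless $\ell=m$ or $x'=x$. Consequently,
\begin{equation}\label{cross}
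\sum_{\ell,x'}g(\ell,x')=\sum_{x'}g(m,x')+\sum_{\ell}g(\ell,x)-g(m,x).
\end{equation}

In any projective plane, the projections from $S$ to $S_1$ and to $S_2$ are bijections, and each fiber of the projection from $S$ to $A$ has as many elements as a line has points. By Lemma~\ref{dual}, the three sums in~\eqref{cross} therefore equal $(n_{-e}+1)\delta_A(x,m)$, $\delta_{S_1}(x,m,m)$, and $\delta_{S_2}(x,x,m)$, respectively. Inserting the values from Lemma~\ref{local} gives
\[
(n_{-e}+1)(b^4-b^3)=2(b^5-b^4)-(b^5-2b^4+b^3)=b^5-b^3.
\]
Since $k\geq 1$, we have $b\neq 1$, and so $n_{-e}=b=q^{-ke}$. This contradicts~\eqref{bad}. We conclude that $n=q^k$.
\end{proof}

\section{The continuation lemma}\label{sec7}

In this section, we prove Lemma~\ref{continuation}. We use only the basic theory of Berkovich spaces, for which we refer to~\cite[Chapters~1, 3, and~4]{Berkovich}. Recall that the analytification $X^{\mathrm{an}}$ of a variety $X$ over $K$ is locally compact and Hausdorff, and that finite morphisms induce proper maps with finite fibers. Each $\xi\in X^{\mathrm{an}}$ has a completed residue field $\mathcal H(\xi)$, which is a valued extension of $K$. We call $\xi$ \textit{regular} if $\mathcal H(\xi)$ is a regular field.

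The set of regular points is closed. Indeed, by Lemma~\ref{fields}, $\xi$ fails to be regular exactly when $|\mu(h(\xi))|<1$ for some rational function $h$ defined at $\xi$ and some irreducible $\mu\in\F_q[T]$ of degree at least two, and each of these conditions is open. Also, since $K$ is admissible, a closed point of $X$ is regular if and only if it is $K$-rational.

\begin{proof}[Proof of Lemma~\ref{continuation}]
We may assume that $\alpha\neq\beta$, as otherwise~(i) holds with $y=\alpha$. We begin by joining $\alpha$ to $\beta$ by an arc. Let $V\subset\A^r$ be the variety over $\F_q$ with generic point $y_0$. It contains $\alpha$ and $\beta$ by~(a), and some coordinate projection $\pi:V\to\A^{2k}$ is \'etale at $y_0$. By Hensel's lemma, $\pi$ identifies the set of points of $V_K^{\mathrm{an}}$ reducing to $y_0$ with an open unit polydisc. The affine line through $\pi(\alpha)$ and $\pi(\beta)$ meets this polydisc in an open disc. Its preimage is an open disc $\Delta\subset\mathcal C_0^{\mathrm{an}}$, for some smooth irreducible curve $\mathcal C_0\subset V_K$.

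Let $[\alpha,\beta]$ be the arc from $\alpha$ to $\beta$ in $\Delta$. Its interior points are the supremum norms of closed discs centered at $\alpha$ or $\beta$. For each such point $\xi$, the field $\mathcal H(\xi)$ contains $H:=K(\mathcal C_0)$, and has residue field $\kappa$ or $\kappa(T)$. So $\xi$ and $H$ are regular.

The generic point $y$ of $\mathcal C_0$ lies on $V$ and specializes to $\alpha$ over $K$. By Lemma~\ref{spec}, it is a line that is generic over $\F_q(w)$. For each Frobenius lift $\sigma$ over $H$, the lines $y$ and $w$ have a unique common point $z_\sigma$ over the fixed field of $\sigma$. This point is algebraic over $\F_q(w,y)$. By uniqueness, any Frobenius lift $\sigma'$ fixing $z_\sigma$ has $z_{\sigma'}=z_\sigma$, so the map $\sigma\mapsto z_\sigma$ is locally constant. Its image $Z$ is therefore finite. It is also stable under $\Aut(\ol H/H)$, and each Frobenius lift fixes exactly one of its elements.

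Let $\mathcal C$ be the disjoint union of the normalizations of $\mathcal C_0$ in the fields $H(z)$, where $z$ runs over representatives for the orbits in $Z$. This curve is finite over $\mathcal C_0$, and is smooth because $K$ is perfect. The tuples $z$ thus define a morphism $\zeta:\mathcal C\to\PP^r$.

Next, we lift the arc to $\mathcal C^{\mathrm{an}}$. The points above an interior point $\xi$ of $[\alpha,\beta]$ correspond to the orbits of $\Aut(\ol{\mathcal H(\xi)}/\mathcal H(\xi))$ on $Z$, and their completed residue fields are the fields $\mathcal H(\xi)(z)$. A Frobenius lift over $\mathcal H(\xi)$ restricts to one over $H$, and so fixes exactly one element of $Z$. By Lemma~\ref{average}, there is exactly one regular point $\gamma(\xi)$ above $\xi$.

Since the regular points form a closed set, those above the interior of the arc map to it by a proper continuous bijection, and hence by a homeomorphism. So $\gamma$ is continuous. The set of its limit points at either end of the arc is nonempty and connected and lies in a finite fiber. Thus $\gamma$ extends continuously to $[\alpha,\beta]$. The endpoints $\gamma(\alpha)$ and $\gamma(\beta)$ are regular closed points, and so are $K$-rational.

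Replace $\mathcal C$ by its component containing the image of $\gamma$. The value of $\zeta$ at the generic point of $\mathcal C$ is then $y\cap w$, computed in any admissible extension of $K(\mathcal C)$. The pair $(y,y\cap w)$ specializes over $K$ to $(\alpha,\zeta(\gamma(\alpha)))$ in $\A^r\times\PP^r$. The first pair has transcendence degree $2k$ over $\F_q(w)$, as does $\alpha$. So Lemma~\ref{spec}, applied in an affine chart, shows that $\zeta(\gamma(\alpha))=\alpha\cap w$.

Let $U\subset(\PP^r)^{\mathrm{an}}$ be the open polydisc of points reducing to $z_0$. We have just seen that the path $\zeta\circ\gamma$ begins in $U$. If it stays in $U$, then~(i) holds with $z=\zeta(\gamma(\beta))$, as witnessed by the curve $\zeta^{-1}(\A^r)$ and its point $\gamma(\beta)$.

Otherwise, let $\xi$ be the first point of the arc with $\zeta(\gamma(\xi))\notin U$. On $U$, each affine coordinate has absolute value at most $1$, and each polynomial over $\OO$ whose reduction does not vanish at $z_0$ has absolute value $1$. By continuity, the same is true at $\zeta(\gamma(\xi))$. Hence the coordinates of this point reduce to a tuple $z_1$ that specializes to $z_0$ over $\kappa$, and $z_1\neq z_0$ by the choice of $\xi$. In particular, $z_1\notin\kappa^r$, so $\xi$ is an interior point of the arc and $\mathcal H(\gamma(\xi))$ contains $K(\mathcal C)$. Embed $\mathcal H(\gamma(\xi))$ in an admissible valued field using Lemma~\ref{fields}. In this field, $y$ reduces to $y_0$ because $\xi\in\Delta$, and $y\cap w$ reduces to $z_1$. So~(ii) holds.
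\end{proof}

\end{document}
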